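# Large-data uniqueness for steady eddy viscosity models and related problems with dissipative heating

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study elliptic systems in which a diffusion coefficient depends on a scalar that is produced by the associated dissipation. Examples are the steady one-equation turbulence model with unbounded eddy viscosities, the thermistor problem and the Stokes–Fourier system. We prove uniqueness for data of any size, in any dimension and with merely integrable dissipation, provided that the coefficient varies no faster than the square root of the scalar. This covers the Prandtl–Kolmogorov law for all values of its constants, and we show that the exponent $1/2$ cannot be increased. For bounded viscosities strictly below this threshold, we also prove uniqueness of finite-energy solutions of the planar Navier–Stokes–Fourier system.

## 1 Introduction

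One-equation turbulence models, which go back to Kolmogorov and Prandtl, close the Reynolds-averaged equations with an eddy viscosity proportional to the square root of the turbulent kinetic energy $k$. The monograph [5] gives a full account. For steady flow along a duct the convective terms vanish, and the model reads

$$
\begin{aligned}
-\operatorname{div}\big((\nu_0+\ell\sqrt k)\nabla u\big)&=f &&\text{in }\Omega,\\
-\operatorname{div}\big((a_0+a_1\sqrt k)\nabla k\big)+e\,k^{3/2}&=(\nu_0+\ell\sqrt k)|\nabla u|^2 &&\text{in }\Omega,
\end{aligned}\tag{1.1}
$$

with $u=k=0$ on $\partial\Omega$. Here $u$ is the mean velocity, $\nu_0,a_0,a_1$ are positive constants, and $\ell,e\in L^\infty(\Omega)$ are nonnegative. The Kirchhoff transformation turns (1.1) into a special case of

$$
-\operatorname{div}\big(\nu(x,\theta)Du\big)=f,\qquad -\operatorname{div}(A\nabla\theta)+\beta(x,\theta)=\nu(x,\theta)|Du|^2+g. \tag{1.2}
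$$

With $D=\nabla$, this system also contains the thermistor problem. With solenoidal $u$ and $D$ the symmetric gradient, it is the Stokes–Fourier system with viscous heating.

The existence theory is well developed. Gallouët and Herbin [12] treated bounded coefficients. Unbounded coefficients were studied by Clain and Touzani [7], by Gallouët, Lederer, Lewandowski, Murat and Tartar [13], and by Dreyfuss [10]. Lederer and Lewandowski [17] considered the Stokes version.

Much less is known about uniqueness. The results that we are aware of require small data, as in [2] for turbulence models and [15] for the thermistor. Alternatively, they require boundary conditions that make the temperature a function of the potential, as in Cimatti's work [6]. The obstacle is the term $(\nu(\theta_1)-\nu(\theta_2))Du_2\cdot D(u_1-u_2)$ in the estimate for the difference of two solutions. Absorbing it requires $Du_2$ to be small, and giving it a meaning requires more than finite energy. To our knowledge, uniqueness for (1.1) with a general force has remained open, even for smooth solutions.

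We settle this question. For differentiable $\nu$, our main hypothesis is

$$
|\theta\,\partial_\theta\nu|\le\tfrac12\,\nu. \tag{1.3}
$$

Theorem 3.2 shows that (1.2) then has at most one solution, whatever the size of the data. It rests on Theorem 3.1, which for nondecreasing $\nu$ gives

$$
\int_\Omega\nu(\max\{\theta_1,\theta_2\})\,|D(u_1-u_2)|^2\le 2\langle f_1-f_2,u_1-u_2\rangle \tag{1.4}
$$

for solutions with forces $f_1$ and $f_2$. Thus eliminating $\theta$ leaves a strongly monotone problem for $u$. It follows that (1.1) is well-posed for every $f\in H^{-1}(\Omega)$, see Corollary 4.3. Theorem 5.1 shows that the constant $1/2$ in (1.3) is optimal, for increasing and for decreasing laws.

The proof combines two known ideas. The first is the uniqueness argument of Lasry and Lions [16] for mean field games. After division by $\nu$, the second equation in (1.2) resembles a Hamilton–Jacobi equation for $u$, and the first resembles a Fokker–Planck equation for the density $\nu$. This suggests cross-testing the equations so that the coupling terms form a nonnegative quadratic expression. The second idea is to test with quotients of two solutions, as Brezis and Oswald [3] and Díaz and Saá [9] did for sublinear equations. Our test functions are the derivatives of the Hellinger integrand $(\sqrt{\theta_1}-\sqrt{\theta_2})^2$, which has also been used for uniqueness in a fourth-order equation [11]. The new observation is that these two ideas are compatible precisely under (1.3).

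The method is not confined to steady problems. Weak solutions of the incompressible Navier–Stokes–Fourier system with temperature-dependent viscosity have been constructed in various settings [1, 4, 18], but we know of no large-data uniqueness theorem in the energy class, even in two dimensions. Theorem 6.1 provides one, for initial velocities in $L^2$ and initial temperatures in $L^1$.

Section 2 fixes the hypotheses and the notion of solution. Stability and uniqueness are proved in Section 3. Section 4 deals with existence and with (1.1), Section 5 with sharpness, and Section 6 with the time-dependent problem.

## 2 Notation and Setting

**Basic notation.** Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected Lipschitz domain. Integrals without a domain are over $\Omega$, and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$. For $n>0$ and $s\ge0$ we set
$$T_n(s)=\min\{s,n\},\qquad h_n(s)=\min\{1,(2-s/n)_+\}.$$
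We write $a\lesssim b$ if $a\le Cb$, where $C$ does not depend on truncation or approximation parameters.

**Spaces.** Let $\Gamma\subset\partial\Omega$ have positive surface measure, and let $W=\{\varphi\in H^1(\Omega):\varphi=0\text{ on }\Gamma\}$. Let $D$ be the gradient or the symmetric gradient. Let $V$ be a closed subspace of $H^1(\Omega;\mathbb R^m)$ on which $\|Dv\|_2$ is an equivalent norm. The two main cases are the following.

- In the *scalar case*, $m=1$, $D=\nabla$, and $V$ consists of the functions that vanish on a set $\Gamma'\subset\partial\Omega$ of positive measure.
- In the *Stokes case*, $D$ is the symmetric gradient and $V$ consists of the solenoidal fields in $H^1_0(\Omega;\mathbb R^d)$.

Natural boundary conditions are understood wherever no Dirichlet condition is imposed.

**Problem data.** We take $f\in V^*$, $0\le g\in L^1(\Omega)$, $u_D\in W^{1,\infty}(\Omega;\mathbb R^m)$ and $0\le\theta_D\in H^1(\Omega)\cap L^\infty(\Omega)$. We put $n_0=1+\|\theta_D\|_\infty$. The matrix $A$ is measurable, bounded, symmetric and uniformly positive definite, and $|\xi|_A^2=A\xi\cdot\xi$.

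The functions $\nu,\beta:\Omega\times[0,\infty)\to[0,\infty)$ are Carathéodory functions, and we usually omit their argument $x$. We assume the following for a.e. $x$.

- **(H1)** There are $\nu_0,C_\nu>0$ with $\nu\ge\nu_0$, $\nu(1)\le C_\nu$, and $\nu(s)\le C_\nu\nu(t)$ for $0\le s\le t$.
- **(H2)** There is $\gamma\in[0,1/2]$ with $(s/t)^{\gamma}\le\nu(t)/\nu(s)\le(t/s)^{1/2}$ for $0<s\le t$.
- **(H3)** The map $s\mapsto\beta(s)/\sqrt s$ is nondecreasing. For each $M$ there is $C_M$, independent of $x$, with $\beta(s)\le C_Ms$ on $[0,M]$.

The last condition in (H1) holds if $\nu$ is nondecreasing or bounded. Hypothesis (H2) is the integrated form of (1.3), and $\gamma=0$ is allowed when $\nu$ is nondecreasing. Together they give

$$
\nu(s)\lesssim1+\sqrt s,\qquad \nu(t)\lesssim\big(1+\sqrt{t/s}\big)\,\nu(s)\qquad\forall s,t>0. \tag{2.1}
$$

**Solutions.** Since the heat source is only integrable, we use renormalized solutions, cf. [8]. Let $\theta:\Omega\to[0,\infty)$ be measurable with $T_n\theta-\theta_D\in W$ for all $n\ge n_0$. We define $\nabla\theta=\nabla T_n\theta$ on $\{\theta<n\}$. A function $\varphi\in W\cap L^\infty(\Omega)$ is called *admissible* if it vanishes on $\{\theta>n\}$ for some $n$.

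Given $0\le q\in L^1(\Omega)$, we say that $\theta$ is a *temperature with source $q$* if $\beta(\theta)\in L^1(\Omega)$,

$$
\lim_{n\to\infty}\frac1n\int_{\{n<\theta<2n\}}|\nabla\theta|^2=0, \tag{2.2}
$$

and

$$
\int A\nabla\theta\cdot\nabla\varphi+\beta(\theta)\varphi=\int q\varphi\qquad\text{for all admissible }\varphi. \tag{2.3}
$$

Summing (2.2) over dyadic levels gives $\|\nabla T_n\theta\|_2^2\lesssim n$ for $n\ge1$.

A *solution* of (1.2) is a pair $(u,\theta)$ such that $u\in u_D+V$, the dissipation $Q=\nu(\theta)|Du|^2$ is integrable, $\theta$ is a temperature with source $Q+g$, and

$$
\int\nu(\theta)Du\cdot Dv=\langle f,v\rangle\qquad\text{for all }v\in V\text{ with }\nu(\theta)|Dv|^2\in L^1(\Omega). \tag{2.4}
$$

If $\nu(\theta)$ is bounded, then (2.4) is the usual weak formulation. For (1.1) it is equivalent to the distributional formulation, as Lemma 4.2 will show.

**Example 2.1 (Power laws).** Suppose that the viscosity or electrical conductivity is proportional to $T^{p}$ and the heat conductivity to $T^{q}$. Here $T$ is the physical temperature, and its boundary values are at least $T_0>0$. In the Kirchhoff variable $\theta=\int_{T_0}^Ts^q\,ds$, hypotheses (H1) and (H2) hold whenever $0\le2p\le q+1$ and $q>-1$. This includes gases with $p=q\in[1/2,1]$, and Spitzer's plasma law $p=3/2$, $q=5/2$.

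## 3 Stability and uniqueness of steady states

### 3.1 Main results

By Lemma 3.3 below, a temperature is either identically zero or positive. For two positive temperatures we set

$$
r=\sqrt{\theta_2/\theta_1},\qquad I(\theta_1,\theta_2)=2\int\sqrt{\theta_1\theta_2}\,|\nabla\log r|_A^2 .
$$

We set $I=0$ if one of them is zero. Throughout, we abbreviate $\nu_i=\nu(\theta_i)$, $\beta_i=\beta(\theta_i)$ and $Q_i=\nu_i|Du_i|^2$.

**Theorem 3.1 (Monotonicity).** *Assume (H1)–(H3). For $i=1,2$, let $(u_i,\theta_i)$ solve (1.2) with sources $(f_i,g_i)$ and the same boundary data. Then*

$$
(1-2\gamma)\int\nu(\max\{\theta_1,\theta_2\})|D(u_1-u_2)|^2+I(\theta_1,\theta_2)\le2\langle f_1-f_2,u_1-u_2\rangle+\|\sqrt{g_1}-\sqrt{g_2}\|_2^2. \tag{3.1}
$$

**Theorem 3.2 (Uniqueness).** *Under (H1)–(H3), problem (1.2) has at most one solution.*

The endpoint $\gamma=1/2$ is included in both statements. The proofs occupy the rest of this section.

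### 3.2 Comparison of two temperatures

We begin with some properties of a single temperature.

**Lemma 3.3.** *Let $\theta$ be a temperature with source $q$.*

1. *If $\theta=0$, then $q=0$ and $\theta_D=0$ on $\Gamma$. Otherwise $\theta$ is bounded away from zero on compact subsets of $\Omega$, and $\log\theta\in H^1_{\rm loc}(\Omega)$.*
2. *If $\theta_D=0$ on $\Gamma$ and $\int A\nabla\theta\cdot\nabla\varphi\le0$ for all admissible $\varphi\ge0$, then $\theta=0$.*

*Proof.* The assertion for $\theta=0$ is immediate from the definition.

Let $0\le\varphi\in C_c^\infty(\Omega)$ and $M>0$. Test (2.3) with $\varphi S(\theta)$, where $S$ equals $1$ on $[0,M]$ and decreases linearly to $0$ on $[M,M+\delta]$. Since $S'\le0$ and $q\ge0$, letting $\delta\to0$ gives
$$\int A\nabla T_M\theta\cdot\nabla\varphi+C_M(T_M\theta)\varphi\ge0.$$
The weak Harnack inequality [14, Theorem 8.18] for this supersolution states that

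$$
\frac1{|B|}\int_BT_M\theta\le C\operatorname*{ess\,inf}_BT_M\theta \tag{3.2}
$$

for all balls with $4B\subset\Omega$. Here $C$ depends only on $\Omega$, $A$ and $C_M$. As $\Omega$ is connected, $\theta$ is either zero or locally bounded away from zero.

In the latter case, the bound $\|\nabla T_n\theta\|_2^2\lesssim n$ and a dyadic sum show that $\nabla\log T_n\theta$ is bounded in $L^2_{\rm loc}$. Since $\theta$ is finite a.e., Poincaré's inequality gives $\log\theta\in H^1_{\rm loc}$.

For the second statement, take $\varphi=h_n(\theta)T_1\theta$ and let $n\to\infty$. By (2.2) we get $\nabla T_1\theta=0$, and $T_1\theta\in W$. ∎

The next lemma controls each source in a norm weighted by the *other* temperature.

**Lemma 3.4 (Hellinger inequality).** *Let $\theta_1,\theta_2$ be positive temperatures with sources $q_1,q_2$ and the same boundary data. Then $B=(r-1)(\beta_2/r-\beta_1)$ is nonnegative, and*

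$$
I(\theta_1,\theta_2)+\int B+\int\Big(q_1r+\frac{q_2}r\Big)\le\int(q_1+q_2). \tag{3.3}
$$

*Proof.* For $\varepsilon\in(0,1)$, let $\rho$ be the projection of $\sqrt{(\theta_2+\varepsilon)/(\theta_1+\varepsilon)}$ onto $[\varepsilon,1/\varepsilon]$. Let $\chi_n=h_n(\theta_1)h_n(\theta_2)$ with $n\ge n_0$.

The functions $(1-\rho)\chi_n$ and $(1-1/\rho)\chi_n$ are Lipschitz functions of $(T_{2n}\theta_1,T_{2n}\theta_2)$. They vanish on $\Gamma$, and wherever either temperature exceeds $2n$. We use the first in the equation for $\theta_1$ and the second in the equation for $\theta_2$, and add.

By (2.2) we have $\|\nabla\chi_n\|_2=o(n^{-1/2})$. For fixed $\varepsilon$, the terms containing $\nabla\chi_n$ are therefore bounded by a multiple of
$$\sum_i\|\nabla T_{2n}\theta_i\|_2\|\nabla\chi_n\|_2=o(1).$$
For the remaining gradient terms, the chain rule gives

$$
A\nabla\theta_1\cdot\nabla(1-\rho)+A\nabla\theta_2\cdot\nabla(1-1/\rho)=2\sqrt{(\theta_1+\varepsilon)(\theta_2+\varepsilon)}\,|\nabla\log\rho|_A^2. \tag{3.4}
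$$

Both sides vanish a.e. on the set where the projection is active.

The sink terms add up to $B_\varepsilon=(\rho-1)(\beta_2/\rho-\beta_1)$. If $\theta_2\ge\theta_1$, then $1\le\rho\le r$, and $\beta_2\ge r\beta_1$ by (H3). If $\theta_2\le\theta_1$, these inequalities are reversed. So $B_\varepsilon\ge0$ in both cases.

Letting $n\to\infty$, we obtain
$$
2\int\sqrt{(\theta_1+\varepsilon)(\theta_2+\varepsilon)}\,|\nabla\log\rho|_A^2+\int B_\varepsilon+\int\Big(q_1\rho+\frac{q_2}{\rho}\Big)\le\int(q_1+q_2).
$$
The integrands on the left are nonnegative and converge a.e. as $\varepsilon\to0$. Fatou's lemma gives (3.3). ∎

### 3.3 A pointwise inequality

For $r,\nu_1,\nu_2>0$ and vectors $p_1,p_2$, define

$$
E=(1+r)\nu_1|p_1|^2+(1+1/r)\nu_2|p_2|^2-2(\nu_1+\nu_2)\,p_1\cdot p_2. \tag{3.5}
$$

This expression is unchanged if we exchange the indices and replace $r$ by $1/r$. It therefore suffices to consider $r\ge1$.

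**Lemma 3.5.** *Let $r\ge1$, $\gamma\in[0,1/2]$ and $t=\nu_2/\nu_1\in[r^{-2\gamma},r]$. Then*

$$
E\ge(1+r)\big(\sqrt{\nu_1}\,|p_1|-\sqrt{\nu_2/r}\,|p_2|\big)^2,\qquad E\ge(1-2\gamma)\,\nu_2|p_1-p_2|^2. \tag{3.6}
$$

*If also $t\le r^{2\gamma}$, then*

$$
E\ge(1-2\gamma)\,\nu_2^{-1}|\nu_1p_1-\nu_2p_2|^2. \tag{3.7}
$$

*Proof.* Since $1/r\le t\le r$, we have $\nu_1+\nu_2\le(\sqrt r+1/\sqrt r)\sqrt{\nu_1\nu_2}$. This gives the first bound.

Next let $c=1-2\gamma$. The quadratic form $\nu_1^{-1}\big(E-c\nu_2|p_1-p_2|^2\big)$ has nonnegative diagonal coefficients $1+r-ct$ and $(1+1/r-c)t$. Its determinant is
$$
(1+r-ct)(1+1/r-c)t-(1+t-ct)^2=t\Big(1-\frac tr\Big)\Big(r-\frac1t-c(r-1)\Big).
$$
This is nonnegative, because $t\le r$ and $1/t\le r^{2\gamma}\le1+2\gamma(r-1)$. The second bound follows.

Finally, $E$ is unchanged when $(\nu_i,p_i)$ is replaced by $(1/\nu_i,\nu_ip_i)$. Applying the second bound to these variables gives (3.7). ∎

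With $r=\sqrt{\theta_2/\theta_1}$, the assumption on $t$ in this lemma is exactly (H2).

### 3.4 Proof of Theorem 3.1

Let $w=u_1-u_2\in V$. Suppose first that $\theta_1=0$. Then $Du_1=0$ by Lemma 3.3, and $\nu_1$ is bounded. Hence $w$ may be used in (2.4) for both solutions, and

$$
\langle f_1-f_2,w\rangle=\int Q_2=\int\nu_2|Dw|^2. \tag{3.8}
$$

This implies (3.1). The case $\theta_2=0$ is symmetric.

Now let both temperatures be positive. Lemma 3.4 with $q_i=Q_i+g_i$ shows that $Q_1r$ and $Q_2/r$ are integrable. By (2.1),
$$
\nu_2|Du_1|^2\lesssim(1+r)Q_1,\qquad\nu_1|Du_2|^2\lesssim(1+1/r)Q_2 .
$$
So $w$ has finite energy for both weights, although neither weight need be bounded. Testing (2.4) with $w$ for both solutions and subtracting gives

$$
\int Q_1+Q_2-(\nu_1+\nu_2)Du_1\cdot Du_2=\langle f_1-f_2,w\rangle. \tag{3.9}
$$

We add twice (3.9) to (3.3), and use the identity
$$g_1r+g_2/r-g_1-g_2=\big(\sqrt{g_1r}-\sqrt{g_2/r}\big)^2-(\sqrt{g_1}-\sqrt{g_2})^2.$$
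With $E$ given by (3.5) for $p_i=Du_i$, the result is

$$
\int E+I(\theta_1,\theta_2)+\int B+\int\big(\sqrt{g_1r}-\sqrt{g_2/r}\big)^2\le2\langle f_1-f_2,w\rangle+\|\sqrt{g_1}-\sqrt{g_2}\|_2^2. \tag{3.10}
$$

The second bound in (3.6) now yields (3.1). ∎

### 3.5 Proof of Theorem 3.2

Consider two solutions with the same data. If $\theta_1=0$, then $g=0$ and $\theta_D=0$ on $\Gamma$, while (3.8) gives $w=0$ and $Q_2=0$. The second part of Lemma 3.3 then gives $\theta_2=0$. We may thus assume that both temperatures are positive.

The right-hand side of (3.10) is zero, so each of the four nonnegative terms on the left vanishes. Since $I=0$ and $\log r\in H^1_{\rm loc}(\Omega)$, the function $r$ is constant. If $r=1$, then $\theta_1=\theta_2$, and (3.9) gives $w=0$.

Suppose that $r\ne1$. The other three terms, together with the first bound in (3.6), give
$$Q_2=rQ_1,\qquad\beta_2=r\beta_1,\qquad g=0.$$
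As $\theta_2=r^2\theta_1$, the two temperatures have the same admissible functions, and $\theta_D=r^2\theta_D$ on $\Gamma$. Hence $\theta_D=0$ on $\Gamma$. For every admissible $\varphi$,
$$
r^2\int A\nabla\theta_1\cdot\nabla\varphi=\int(Q_2-\beta_2)\varphi=r\int(Q_1-\beta_1)\varphi=r\int A\nabla\theta_1\cdot\nabla\varphi .
$$
So $\int A\nabla\theta_1\cdot\nabla\varphi=0$. Lemma 3.3 gives $\theta_1=0$, a contradiction. ∎

## 4 Well-posedness of the turbulence model

### 4.1 Existence

Existence results of the following kind are known [10, 12, 13]. We include a proof so that existence and uniqueness refer to the same class of solutions.

**Proposition 4.1.** *Assume (H1)–(H3). In the scalar case, and in general if $\nu$ is bounded, problem (1.2) has a solution.*

*Proof.* We may replace $\theta_D$ by the function with the same trace on $\Gamma$ that satisfies $\int A\nabla\theta_D\cdot\nabla\varphi=0$ for all $\varphi\in W$. The maximum principle preserves its bounds.

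*Approximation.* Fix $j\in\mathbb N$. Given $0\le\bar\theta\in L^2(\Omega)$, solve the linear problem for $u$ with coefficient $\nu(T_j\bar\theta)$. Then solve the monotone problem for $\theta\in\theta_D+W$ with the bounded source $T_j(\nu(T_j\bar\theta)|Du|^2+g)$. The solution is nonnegative and bounded in $H^1\cap L^\infty$ independently of $\bar\theta$, and the map $\bar\theta\mapsto\theta$ is continuous in $L^2$. Schauder's theorem gives a fixed point $(u_j,\theta_j)$.

In this proof we write $\mu_j=\nu(T_j\theta_j)$, $Q_j=\mu_j|Du_j|^2$ and $q_j=T_j(Q_j+g)$.

*Bounds.* Testing with $u_j-u_D$ and using (2.1) gives $\|Q_j\|_1\lesssim1+\int\sqrt{\theta_j}$. For $n\ge n_0$, testing with $T_n\theta_j-\theta_D$ and using Poincaré's inequality gives
$$
\|T_n\theta_j\|_{H^1}^2\lesssim n(1+\|q_j\|_1),\qquad|\{\theta_j\ge n\}|\lesssim(1+\|q_j\|_1)/n .
$$
Hence $\int\sqrt{\theta_j}\lesssim(1+\|q_j\|_1)^{1/2}$, and $\|q_j\|_1$ and $\|Q_j\|_1$ are bounded.

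Along a subsequence, $\theta_j\to\theta$ a.e., while $T_n\theta_j\rightharpoonup T_n\theta$ and $u_j\rightharpoonup u$ in $H^1$. The functions $\sqrt{\theta_j}$ are equi-integrable, so $\mu_j\to\mu=\nu(\theta)$ in $L^1$. Consequently $\sqrt{\mu_j}Du_j\rightharpoonup\sqrt\mu Du$ in $L^2$.

*The equation for $u$.* If $\nu$ is bounded, (2.4) follows at once. In the scalar case, let $v\in V\cap L^\infty$ satisfy $\mu|\nabla v|^2\in L^1$, and test with $h_n(\theta_j)v$. Since $\int\mu_j|\nabla h_n(\theta_j)|^2\lesssim n^{-1/2}$, we get
$$
\Big|\int h_n(\theta_j)\mu_j\nabla u_j\cdot\nabla v-\langle f,h_n(\theta_j)v\rangle\Big|\lesssim n^{-1/4}\|v\|_\infty .
$$
Let $j\to\infty$ and then $n\to\infty$, noting that $h_n(\theta)v\to v$ in $H^1$. This proves (2.4) for bounded $v$. The general case follows by truncating $v$.

*The equation for $\theta$.* We may take $v=u-u_D$ in (2.4), and therefore
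$$
\int Q_j=\langle f,u_j-u_D\rangle+\int\mu_jDu_j\cdot Du_D\ \longrightarrow\ \int\mu|Du|^2 .
$$
So $\sqrt{\mu_j}Du_j$ converges strongly, and $q_j\to Q+g$ in $L^1$. In particular, $\omega(n)=\sup_j\int_{\{\theta_j>n\}}q_j$ tends to zero. Testing with $1-h_n(\theta_j)$ gives
$$
\frac1n\int_{\{n<\theta_j<2n\}}|\nabla\theta_j|_A^2+\int\beta(\theta_j)(1-h_n(\theta_j))\le\omega(n).
$$
By lower semicontinuity, (2.2) holds and $\beta(\theta)\in L^1$. Finally, we test with $h_n(\theta_j)\varphi$ for admissible $\varphi$. The term containing $h_n'$ is at most $\omega(n)\|\varphi\|_\infty$. Letting $j\to\infty$ and then $n\to\infty$ proves (2.3). ∎

### 4.2 Distributional solutions

For unbounded weights, smooth functions need not be dense in the energy space. This is why several notions of solution are compared in [10, 13]. For (1.1) no ambiguity arises.

**Lemma 4.2.** *Let $V=H^1_0(\Omega)$ and $D=\nabla$, and suppose that $C_M$ in (H3) is independent of $M$. If $\theta$ is a temperature, then $C_c^\infty(\Omega)$ is dense in $X=\{v\in H_0^1(\Omega):\int\nu(\theta)|\nabla v|^2<\infty\}$.*

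*Proof.* By truncation it suffices to approximate bounded $v\in X$. Since $\int\nu(\theta)|\nabla h_n(\theta)|^2\lesssim n^{-1/2}$, we have $h_n(\theta)v\to v$ in $X$. So we may assume that $v$ vanishes on $\{\theta>n\}$ for some $n$. For functions with this property, the norms of $X$ and $H_0^1$ are equivalent.

Choose compactly supported $\varphi_j\ge0$ with $\varphi_j\to|v|$ in $H^1$. Then $\max\{-\varphi_j,\min\{v,\varphi_j\}\}\to v$ in $X$, so we may also assume that $v$ has compact support.

Let $\eta_\delta$ be a standard mollifier. The constant in (3.2) is now independent of $M$, so (3.2) holds for $\theta$ itself. With (2.1), this gives $\eta_\delta*\nu(\theta)\lesssim1+\sqrt\theta$ a.e. on the support of $v$, for small $\delta$. Therefore
$$
\int\nu(\theta)|\nabla(\eta_\delta*v)|^2\le\int(\eta_\delta*\nu(\theta))|\nabla v|^2\lesssim(1+\sqrt n)\|\nabla v\|_2^2 .
$$
Thus $\eta_\delta*v\rightharpoonup v$ in $X$, and $v$ belongs to the closure of $C_c^\infty(\Omega)$. ∎

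### 4.3 Application to the model (1.1)

Set $\theta=K(k)=a_0k+\frac23a_1k^{3/2}$. A solution of (1.1) is a pair $(u,k)$ with $u\in H_0^1(\Omega)$, $k\ge0$ and integrable dissipation. The first equation is required to hold in distributions, and the second in the renormalized sense (2.2)–(2.3) for $K(k)$.

**Corollary 4.3.** *For every $f\in H^{-1}(\Omega)$, problem (1.1) has exactly one solution. The solutions for forces $f_1$ and $f_2$ satisfy*
$$\|\nabla(u_1-u_2)\|_2\le\frac2{\nu_0}\|f_1-f_2\|_{H^{-1}(\Omega)},$$
*where the $H^{-1}$-norm is dual to $\|\nabla\cdot\|_2$.*

*Proof.* We have $1\le kK'(k)/K(k)\le3/2$. Hence, for $0<k_1\le k_2$,
$$
1\le\frac{\nu_0+\ell\sqrt{k_2}}{\nu_0+\ell\sqrt{k_1}}\le\sqrt{\frac{k_2}{k_1}}\le\sqrt{\frac{K(k_2)}{K(k_1)}} .
$$
So (H1) and (H2) hold with $\gamma=0$. Moreover, $k^{3/2}/\sqrt{K(k)}$ is increasing and $e\,k^{3/2}\lesssim K(k)$. So (H3) holds with $C_M$ independent of $M$. By Lemma 4.2, every solution satisfies (2.4). The claims follow from Proposition 4.1 and Theorems 3.1 and 3.2. ∎

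## 5 Sharpness of the exponent

We now show that neither exponent in (H2) may exceed $1/2$.

**Theorem 5.1 (Non-uniqueness).** *Let $1/2<|\alpha|<1$. There are $\varepsilon\in(0,1)$, constants $0<s_0<s_1$ and a smooth positive function $\sigma$ with the following property. Consider the scalar case on $\Omega=(\varepsilon,1)\times(0,1)^{d-1}$, with $\Gamma=\Gamma'=\partial\Omega\cap\{x_1\in\{\varepsilon,1\}\}$, with $A$ the identity, $\beta=0$, $g=0$, and*
$$\nu(x,s)=\sigma(x_1)\min\{\max\{s,s_0\},s_1\}^{\alpha}.$$
*Then (1.2) has at least three solutions for some smooth $f$, $u_D$ and $\theta_D$.*

*Proof.* We seek solutions that depend only on $x_1$, which we denote by $x$. Choose $b\in(0,1)$ so close to $1$ that
$$\alpha_*=\frac{1+b}{4b}<|\alpha|.$$
Let $\kappa=b(1-b)$, $\sigma(x)=x^{1-b\alpha}$, $s_0=\varepsilon^b/2$ and $s_1=2$. We write $L=\log(1/\varepsilon)$, which will be taken large.

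*Reduction to a scalar equation.* For $J\in L^2(\varepsilon,1)$ and $c\in\mathbb R$, consider

$$
-\theta''=\frac{(c+J)^2}{\nu(x,\theta)},\qquad\theta(\varepsilon)=\varepsilon^b,\quad\theta(1)=1. \tag{5.1}
$$

A solution exists by Schauder's theorem, and it is concave, hence positive. Two solutions satisfy Picone's identity
$$
\int_\varepsilon^1\Big(\frac{-\theta''}{\theta}+\frac{\tilde\theta''}{\tilde\theta}\Big)(\theta^2-\tilde\theta^2)=\int_\varepsilon^1(\theta^2+\tilde\theta^2)\,\big|(\log(\theta/\tilde\theta))'\big|^2 .
$$
The left-hand side is nonpositive, because $s\nu(x,s)$ is increasing in $s$. So the solution $\theta_c$ is unique. By compactness, it depends continuously on $(c,J)$ in the uniform norm. Define
$$
u_c(x)=\int_\varepsilon^x\frac{c+J}{\nu(\cdot,\theta_c)},\qquad U(c)=u_c(1).
$$
Then $(u_c,\theta_c)$ solves (1.2) with $f=-J'$, and $u_c$ has boundary values $0$ and $U(c)$. Different values of $c$ give different solutions.

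The function $U$ is continuous, and $U(c)\to\pm\infty$ as $c\to\pm\infty$. If $U(c_1)>U(c_2)$ for some $c_1<c_2$, then $U$ takes every intermediate value at least three times. This inequality persists when $J$ is replaced by a nearby smooth function. It therefore suffices to find $J\in L^2$ with $U'(0)<0$.

*Linearization.* Let $t=-\log x\in(0,L)$, and take
$$J=\varsigma(t)\sqrt\kappa\,x^{(b-1)/2},$$
where $\varsigma$ takes the values $\pm1$ and is chosen below. For $c=0$ the solution of (5.1) is $\theta=x^b$, and $\nu(x,x^b)=x$.

Write the derivative of $\theta_c$ at $c=0$ as $2\kappa^{-1/2}x^{(1+b)/2}y(t)$. Differentiating (5.1) and the definition of $U$, and using $4\kappa\alpha_*=1-b^2$, we find

$$
-y''+by'+\kappa(\alpha_*+\alpha)y=\kappa\varsigma,\quad y(0)=y(L)=0,\qquad U'(0)=L-2\alpha\int_0^L\varsigma y\,dt. \tag{5.2}
$$

The characteristic roots $\lambda_\pm=\frac12\big(b\pm\sqrt{1+4\kappa\alpha}\big)$ are real and distinct. Thus the linearized problem is invertible, and the implicit function theorem justifies the differentiation.

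*The case $\alpha>\alpha_*$.* Here $\lambda_-<0<\lambda_+$, and we take $\varsigma=1$. The maximum principle gives
$$y\ge\frac{1-e^{\lambda_-t}-e^{\lambda_+(t-L)}}{\alpha_*+\alpha}.$$
Hence $U'(0)\le L(\alpha_*-\alpha)/(\alpha_*+\alpha)+C$, with $C$ independent of $L$. This is negative for large $L$.

*The case $\alpha<-\alpha_*$.* Here $0<\lambda_-<\lambda_+$. Take $\varsigma=1$ on $(0,t_0)$ and $\varsigma=-1$ on $(t_0,\infty)$, with $t_0$ so large that
$$
C_1=\frac{\kappa}{\lambda_+-\lambda_-}\int_0^\infty(e^{-\lambda_-s}-e^{-\lambda_+s})\varsigma(s)\,ds>0 .
$$
By variation of constants, the differential equation in (5.2) has a solution $y_0$ on $(0,\infty)$ with $y_0(0)=0$ and $y_0=C_0+C_1e^{\lambda_-t}$ for $t>t_0$. Then
$$
y=y_0-y_0(L)\frac{e^{\lambda_+t}-e^{\lambda_-t}}{e^{\lambda_+L}-e^{\lambda_-L}},\qquad\int_0^L\varsigma y\,dt=-C_1e^{\lambda_-L}\Big(\frac1{\lambda_-}-\frac1{\lambda_+}+o(1)\Big)
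$$
as $L\to\infty$. Since $\alpha<0$, we again have $U'(0)<0$ for large $L$. ∎

**Remark 5.2 (Spatial dependence).** The example uses the factor $\sigma(x_1)$, which plays the role of a variable mixing length. We do not determine the optimal exponent for the smaller class in which both $\nu$ and $A$ are independent of $x$.

## 6 The planar Navier–Stokes–Fourier system

### 6.1 Setting and main result

Let $d=2$, let $V$ and $D$ be as in the Stokes case, and let $H$ be the closure of $V$ in $L^2$. In this section $V$ carries the norm $\|\nabla\cdot\|_2$. On $(0,T)\times\Omega$ we consider

$$
\begin{aligned}
\partial_tu+\operatorname{div}(u\otimes u)-\operatorname{div}(\nu(\theta)Du)+\nabla p&=f,\qquad\operatorname{div}u=0,\\
\partial_t\theta+u\cdot\nabla\theta-\Delta\theta&=\nu(\theta)|Du|^2,
\end{aligned}\tag{6.1}
$$

with $u=0$ and $\partial_n\theta=0$ on $\partial\Omega$. We assume that $\nu$ lies between two positive constants, and that for some $\gamma<1/2$,

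$$
|\log\nu(t)-\log\nu(s)|\le\gamma\,|\log t-\log s|\qquad\forall s,t>0. \tag{6.2}
$$

The ratio $\sup\nu/\inf\nu$ is not restricted.

The velocity is sought in the energy class $\mathcal X=L^2(0,T;V)\cap H^1(0,T;V^*)$. This space embeds in $C([0,T];H)$ and in $L^4((0,T)\times\Omega)$, see [20].

We recall some standard facts about the linear equation $\partial_tz+u\cdot\nabla z-\Delta z=q$, with $u\in\mathcal X$, the Neumann condition and $z(0)=z_0$. For square-integrable data it has a unique weak solution in $L^2(0,T;H^1)\cap H^1(0,T;(H^1)^*)$. The solution map preserves order and constants, and
$$\|z(t)\|_1\le\|z_0\|_1+\int_0^t\|q\|_1\,ds.$$
It therefore has a unique continuous extension $S_u(z_0,q)\in C([0,T];L^1)$ to integrable data.

The drift does not contribute to the $L^2$-energy identity. Nash's argument [19] and Duhamel's formula thus give

$$
\|S_u(z_0,q)(t)\|_2\lesssim t^{-1/2}\|z_0\|_1+\int_0^t(t-s)^{-1/2}\|q(s)\|_1\,ds \tag{6.3}
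$$

for a.e. $t$, with a constant depending only on $\Omega$ and $T$.

A *finite-energy solution* of (6.1) is a pair $(u,\theta)$ such that $u\in\mathcal X$ satisfies the momentum equation in $L^2(0,T;V^*)$, $u(0)=u_0$, and $\theta=S_u(\theta_0,\nu(\theta)|Du|^2)$.

**Theorem 6.1.** *Let $u_0\in H$, $f\in L^2(0,T;V^*)$, and $\theta_0\in L^1(\Omega)$ with $\theta_0\ge c>0$. Under (6.2), system (6.1) has at most one finite-energy solution.*

### 6.2 Proof of Theorem 6.1

Convection produces a term $\int\theta|w|^2$, where $w$ is the difference of the velocities. This term is critical for integrable heat sources, and Ladyzhenskaya's inequality alone misses the required bound by a logarithm. The next lemma recovers it by treating each Stokes mode separately.

**Lemma 6.2.** *Let $w\in\mathcal X$ with $w(0)=0$, let $\tau\le T$, and set $N^2=\int_0^\tau\|\nabla w\|_2^2+\|\partial_tw\|_{V^*}^2\,dt$. Then, with a constant depending only on $\Omega$,*
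$$
\sup_{t\le\tau}\|w(t)\|_2^2+\|w\|_{L^4((0,\tau)\times\Omega)}^2+\sup_{0\le s<\tau}\int_s^\tau\frac{\|w(t)\|_4^2}{\sqrt{t-s}}\,dt\lesssim N^2 .
$$

*Proof.* Let $w_k(t)$ be the coefficients of $w$ in the orthonormal basis of Stokes eigenfunctions, with eigenvalues $\lambda_k$. Then
$$\sup_{t\le\tau}w_k^2\le N_k^2:=\int_0^\tau\lambda_kw_k^2+\lambda_k^{-1}(w_k')^2\,dt,\qquad\sum_kN_k^2=N^2.$$
This bounds the first term, and Ladyzhenskaya's inequality then bounds the second.

Interpolation between $H$ and $V$, followed by the embedding $H^{1/2}\subset L^4$, gives $\|w\|_4^2\lesssim\sum_k\lambda_k^{1/2}w_k^2$. Splitting the time integral at $t-s=1/\lambda_k$, we obtain
$$
\int_s^\tau\frac{\lambda_k^{1/2}w_k^2}{\sqrt{t-s}}\,dt\le2\sup_{t\le\tau}w_k^2+\lambda_k\int_0^\tau w_k^2\,dt\le3N_k^2 .
$$
Summation over $k$ bounds the third term. ∎

*Proof of Theorem 6.1.* Let $(u_i,\theta_i)$ be two solutions and let $w=u_1-u_2$. We write $\Omega_\tau=(0,\tau)\times\Omega$.

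For $j\ge c$, put $z_i=S_{u_i}(T_j\theta_0,T_jQ_i)$. These are bounded weak solutions with $c\le z_i\le\theta_i$, and $z_i\to\theta_i$ in $C([0,T];L^1)$ as $j\to\infty$. Let $\rho=\sqrt{z_2/z_1}$. We test the two equations with $1-\rho$ and $1-1/\rho$, which are the partial derivatives of $(\sqrt{z_1}-\sqrt{z_2})^2$.

As in (3.4), the diffusion terms add up to $2\int\sqrt{z_1z_2}\,|\nabla\log\rho|^2$. Since the velocities are solenoidal and vanish on $\partial\Omega$, the convective terms add up to
$$
\int(1-\rho)\,w\cdot\nabla z_1=\int\sqrt{z_1z_2}\;w\cdot\nabla\log\rho\ge-2\int\sqrt{z_1z_2}\,|\nabla\log\rho|^2-\frac18\int\sqrt{z_1z_2}\,|w|^2 .
$$
We integrate in time and let $j\to\infty$. Fatou's lemma gives
$$
\|(\sqrt{\theta_1}-\sqrt{\theta_2})(\tau)\|_2^2+\int_{\Omega_\tau}\Big(Q_1r+\frac{Q_2}r\Big)\le\int_{\Omega_\tau}(Q_1+Q_2)+\frac1{16}\int_{\Omega_\tau}(\theta_1+\theta_2)|w|^2 .
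$$
Next we test the difference of the momentum equations with $2w$ and add. With $E$ as in (3.5), we obtain

$$
\|(\sqrt{\theta_1}-\sqrt{\theta_2})(\tau)\|_2^2+\int_{\Omega_\tau}E\le\frac1{16}\int_{\Omega_\tau}(\theta_1+\theta_2)|w|^2+2\|\nabla u_2\|_{L^2(\Omega_\tau)}\|w\|_{L^4(\Omega_\tau)}^2. \tag{6.4}
$$

By (6.2), Lemma 3.5 and the bounds on $\nu$,
$$|Dw|^2+|\nu_1Du_1-\nu_2Du_2|^2\lesssim E.$$
Korn's inequality, the equation for $w$ and Lemma 6.2 therefore give

$$
N^2\lesssim\int_{\Omega_\tau}E+\sum_{i=1}^2\|u_i\|_{L^4(\Omega_\tau)}^2\,N^2. \tag{6.5}
$$

For any $M>0$ we have $\theta_i\le M+S_{u_i}((\theta_0-M)_+,Q_i)$. Combining (6.3) with Fubini's theorem and Lemma 6.2, we get

$$
\int_{\Omega_\tau}\theta_i|w|^2\lesssim\Big(M\tau+\|(\theta_0-M)_+\|_1+\|Q_i\|_{L^1(\Omega_\tau)}\Big)N^2. \tag{6.6}
$$

Choose first $M$ large and then $\tau$ small. Then (6.4)–(6.6) give $N^2\le\frac12N^2$, so $w=0$ on $[0,\tau]$. By (6.4), also $\theta_1=\theta_2$ there.

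Finally, let $t_*$ be the largest time up to which the solutions agree. They agree at $t_*$ by continuity in $H\times L^1$, and the temperature at that time is at least $c$. If $t_*<T$, the same argument started at $t_*$ gives a contradiction. ∎

## 7 Conclusion

Systems with dissipative heating have a monotone structure when the coefficient varies no faster than the square root of the temperature. This gives well-posedness of the turbulence model (1.1) for arbitrary forces, and large-data uniqueness for the steady thermistor and Stokes–Fourier problems under (H1)–(H3). The exponent is optimal in this class. Below it, the same structure yields uniqueness of finite-energy planar flows.

Three questions lie outside our results. The steady theory does not include convection. It requires the diffusivity of $k$ to be a product of a function of $x$ and a function of $k$. For the Stokes case with unbounded viscosity, and in Section 6, we have proved uniqueness but have not addressed existence in the stated classes.
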